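\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\X}{\Gamma\backslash G}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Prime orbits in homogeneous dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that dense unipotent orbits on homogeneous spaces of connected Lie groups remain dense when sampled at the primes, apart from countably many lower-dimensional families of possible exceptions. For horocycle flows, there are at most countably many exceptional horocycles on all finite-area hyperbolic surfaces taken together. For semisimple groups we also obtain a statement with no exceptional points: given a nonempty open set and any sufficiently large $s$, every dense orbit lies in that set at time $sp$ for infinitely many primes $p$.
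\end{abstract}

\maketitle

\section{Introduction}

The M\"obius function governs the primes through the identity
\[
\Lambda(n)=-\sum_{d\mid n}\mu(d)\log d,
\]
where $\Lambda$ is the von Mangoldt function. For this reason, an estimate
\begin{equation}\label{eq: mobius}
\sum_{n\leq N}\mu(n)a_n=o(N)
\end{equation}
is regarded as the first step towards evaluating $\sum_{p\leq N}a_p$. It is only a first step, because the primes have density $1/\log N$ and a qualitative bound cannot see them.

Sarnak has conjectured that (\ref{eq: mobius}) holds for every sequence observed in a dynamical system of zero entropy \cite{S}. For unipotent translations on homogeneous spaces, this was proved by Green and Tao for nilmanifolds \cite{GT2}, by Bourgain, Sarnak and Ziegler for horocycle flows \cite{BSZ}, and by Peckner for all connected Lie groups \cite{P}. The last two results rest on Ratner's theorems and come without a rate. As Peckner points out, this keeps them from applying to the primes.

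The expected behavior at the primes is easy to state. Let $G$ be a real connected Lie group, $\Gamma\subset G$ a lattice, $m$ the invariant probability measure on $X=\X$, and $U=\{u^t\}$ a nontrivial one-parameter Ad-unipotent subgroup. Call $x\in X$ \emph{generic} if $\{xu^n:n\geq1\}$ is dense in $X$, and call $\{xu^p:p\text{ prime}\}$ its \emph{prime orbit}. A conjecture going back to Margulis and Shah asserts that the prime orbit of every generic point is dense, and indeed equidistributed; see \cite{Go,SU,FKR}.

The conjecture is known for tori, by Vinogradov, and for nilmanifolds \cite{GT2}. The ergodic theorem of Bourgain and Wierdl \cite{B,W} deals with almost every point, and Katz has used quantitative mixing to bound the dimension of exceptional sets in such theorems \cite{Ka}. For an individual generic point of $SL_2(\Z)\backslash SL_2(\R)$, Sarnak and Ubis showed that the closure of the prime orbit has measure at least $1/10$ \cite{SU}, and Streck obtained non-concentration for other lattices \cite{St}. Density along almost primes is treated in \cite{SU,Mc}. Forni, Kanigowski and Radziwi\l\l\ proved equidistribution along products of two primes for $SL_2(\Z)$ and for cocompact arithmetic lattices in $SL_2(\R)$ \cite{FKR}. Assuming the Hardy--Littlewood conjecture, Kanigowski and Radziwi\l\l\ proved density of prime orbits on noncompact quotients of $PSL_2(\R)$ \cite{KR}.

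In this paper we prove the density conjecture for every $G$ and $\Gamma$, up to countably many families of possible exceptions.

\begin{thm}\label{thm: main}
Let $G$, $\Gamma$ and $U$ be as above. Every sequence of integers tending to infinity has a subsequence $(N_j)$ with the following property. There are countably many points $y_i\in X$ and proper closed subgroups $L_i\subset G$ such that, for every generic $x\notin\bigcup_i y_iL_i$ and every bounded continuous function $f$ on $X$,
\[
\frac1{\pi(N_j)}\sum_{p\leq N_j}f(xu^p)\to\int_X f\,\mathrm{d}m\quad\text{as }j\to\infty.
\]
In particular, all these points have dense prime orbits. If $G$ is semisimple without compact factors and $\Gamma$ is irreducible, then every $L_i$ may be taken to be the centralizer of $U$.
\end{thm}

The conjecture applies equally to $u^s$ for any time step $s>0$. When $G$ is semisimple, the exceptions fade away as the step grows, and they do so uniformly in the starting point.

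\begin{thm}\label{thm: step}
Suppose that $G$ is semisimple, and let $X^\circ$ be the set of points with dense $U$-orbit. For every nonempty open set $O\subset X$ there is an $s_0$ such that, for every $s\geq s_0$ and \textbf{every} $x\in X^\circ$, we have $xu^{sp}\in O$ for infinitely many primes $p$.

More precisely, every sequence of integers tending to infinity has a subsequence $(N_j)$ such that, for all $f\in C_c(X)$,
\[
\lim_{s\to\infty}\ \sup_{x\in X^\circ}\ \limsup_{j\to\infty}\bigg|\frac1{\pi(N_j)}\sum_{p\leq N_j}f(xu^{sp})-\int_Xf\,\mathrm{d}m\bigg|=0.
\]
\end{thm}

Taking $s$ to be a prime, we see that every dense orbit visits $O$ at infinitely many products of two primes, one of which can be fixed in advance and depends only on $O$.

For horocycle flows we can treat all lattices at once. Let $G=SL_2(\R)$ and $u^t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$. By Hedlund's theorem \cite{He}, every $U$-orbit is periodic or dense. Write $\Gamma_x\subset G$ for the stabilizer of a point $x$. We call two points $x,x'$, possibly on different quotients of $G$, \emph{equivalent} if $\Gamma_x\cap\Gamma_{x'u^c}$ is a lattice for some $c\in\R$.

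\begin{thm}\label{thm: sl2}
Let $x_i\in\Gamma_i\backslash SL_2(\R)$ be any family of pairwise inequivalent non-periodic points, the lattices $\Gamma_i$ being arbitrary. Let $v_i$ be the measure of the closure of the prime orbit of $x_i$. Then
\[
\sum_i\Big(\frac1{v_i}-1\Big)\leq90.
\]
Consequently, on any given quotient, the non-periodic points whose prime orbit is not dense lie on countably many horocycles. Outside countably many conjugacy classes of lattices, there are no such points at all.
\end{thm}

Thus on all but countably many closed hyperbolic surfaces, every horocycle is dense at prime times. The proof does not locate the possible exceptions. On the modular surface, a separate argument rules out an explicit class of points.

\begin{thm}\label{thm: explicit}
Let $\Gamma=SL_2(\Z)$, $x=\Gamma g$ and $\alpha=g\cdot\infty\in\R$. Suppose that, for some $w>8/3$, there are infinitely many reduced fractions $r/q$ with $0<\alpha-r/q<q^{-w}$. Then the prime orbit of $x$ is dense.
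\end{thm}

This applies, for example, to $\alpha=\sum_k2^{-3^k}$ and to Liouville's constant.

These results fall short of the full conjecture in two respects. We do not show that the exceptional set in Theorem \ref{thm: main} is empty, and we obtain equidistribution only along subsequences. The exceptional orbits resemble Landau--Siegel zeros: we show that many of them cannot coexist, without excluding any one. For the same reason, the constant $s_0$ is ineffective. Remark \ref{rem: sharp} explains why removing the exceptions requires more information about the primes than we use.

\subsection{Necessary background}
The criterion used in \cite{BSZ,P} compares one orbit with itself at two different speeds. Ours compares many different orbits with one another. We write $\E$ for an average, $e(t)=e^{2\pi it}$, and
\[
A_N(F)=\frac1{\pi(N)}\sum_{p\leq N}F(p).
\]

\begin{defi}
Let $F:\mathbb{N}\to\mathbb{C}$ be bounded.
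\begin{enumerate}
\item $F$ has \emph{mean $\gamma$ on progressions} if $\E_{n\leq N}F(qn+a)\to\gamma$ as $N\to\infty$, for all integers $q\geq1$ and $a\geq0$.
\item Let $\kappa\geq0$ be an integer. $F$ has \emph{exponent} $\kappa$ if there is a constant $A\geq1$ with the following property. For every integer $\ell\geq1$ and every $0<\eta\leq1$, there is a set $W\subset\mathbb{C}^\ell$ of at most $A\ell^\kappa\eta^{-A}$ words such that each block $(F(n+1),\dots,F(n+\ell))$ is within $\eta$ of some word of $W$ in the supremum norm.
\end{enumerate}
\end{defi}

If $F$ and $F'$ have exponents $\kappa$ and $\kappa'$, then $F+F'$ and $F\overline{F'}$ have exponent $\kappa+\kappa'$.

\begin{thm}[A Bessel inequality for the primes]\label{thm: criterion}
Let $F_1,\dots,F_r$ be bounded sequences of exponent $\kappa$, and let $\gamma=(\gamma_{ij})$ be a Hermitian matrix with operator norm $\|\gamma\|$. Suppose that $F_i\overline{F_j}$ has mean $\gamma_{ij}$ on progressions whenever $i\neq j$. Suppose also that, for each $i$, either $|F_i|^2$ has mean $\gamma_{ii}$ on progressions or $|F_i|^2\leq\gamma_{ii}$ everywhere. Then
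\[
\limsup_{N\to\infty}\sum_{i=1}^r|A_N(F_i)|^2\leq(12\kappa+6)\|\gamma\|.
\]
\end{thm}

Two features matter. The constant is independent of $r$, and the hypotheses involve no rate of convergence. We can therefore verify them with Ratner's theorems in their qualitative form.

Inequalities of this shape are classical for Dirichlet characters and for exponentials \cite{E,GT1}, where good estimates in progressions are available. We use the same Selberg majorant as \cite{RR,GT1}. In place of those estimates we use a high moment and a union bound over words, as in Sarnak's deduction of his conjecture from Chowla's \cite{S}. The moment itself is computed in the manner of Montgomery and Vaughan \cite{MV}.

\begin{thm}[Ratner; \cite{R2} Theorem B and Corollary A, \cite{R1} Theorem 1.1]\label{thm: ratner}
Let $G$ be a connected Lie group, $\Gamma\subset G$ a lattice and $U=\{u^t\}$ a one-parameter Ad-unipotent subgroup. For every $x=\Gamma g$ there is a closed connected subgroup $H\supset U$ such that $\overline{xU}=xH$ carries an $H$-invariant probability measure $\nu$. This measure is ergodic for $U$, and
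\[
\lim_{T\to\infty}\frac1T\int_0^Tf(xu^t)\,\mathrm{d}t=\int f\,\mathrm{d}\nu
\]
for all bounded continuous $f$. As $g$ varies, the groups $gHg^{-1}$ range over a countable family.
\end{thm}

In Section \ref{sec: criterion} we prove Theorem \ref{thm: criterion} and prepare to apply it to unipotent orbits. Section \ref{sec: sl2} treats $SL_2(\R)$, where the method is most transparent. Section \ref{sec: semisimple} contains the proofs of Theorem \ref{thm: step} and of the irreducible case of Theorem \ref{thm: main}. In Section \ref{sec: general} we split off a torus factor and finish the proof for general $G$.

\section{The criterion}\label{sec: criterion}

\subsection{Ramanujan sums}
Let $c_q(n)=\sum_{a\in(\Z/q\Z)^\times}e(an/q)$, and let $\tau$ be the divisor function. We have $|c_q(n)|\leq\sum_{d\mid(q,n)}d$. Hence, for all $n$ and all $\ell\geq q$,
\begin{equation}\label{eq: L1}
\E_{h\leq\ell}|c_q(n+h)|\leq2\tau(q).
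\end{equation}
On average over $q$, a sequence of finite exponent saves a power over this bound.

\begin{lem}\label{lem: ramanujan}
Let $F$ have exponent $\kappa$, and put $k=\kappa+1$. There is a $\delta=\delta(F)>0$ such that, for all integers $Q\geq1$ and $N\geq Q^{3k}$,
\[
\frac1Q\sum_{Q\leq q<2Q}\mu^2(q)\Big|\E_{n\leq N}F(n)c_q(n)\Big|\ll_F Q^{-\delta}.
\]
\end{lem}

\begin{proof}
We may assume that $|F|\leq1$. Below, $q$ runs over the squarefree integers in $[Q,2Q)$, and $\eps>0$ is arbitrarily small. The quantity to be bounded equals $\E_{n\leq N}F(n)g(n)$, where
\[
g=\frac1Q\sum_q\theta_qc_q
\]
for suitable $\theta_q$ of modulus one.

Put $\ell=2Q$ and $\eta=Q^{-1/(2A)}$, and let $W$ be the corresponding set of words. Then $|W|\ll Q^{\kappa+1/2}$. After discarding unused words, we may assume that all of them are bounded by $2$. For $w\in W$ set
\[
g_w(n)=\E_{h\leq\ell}w(h)g(n+h).
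\]
Since $|g|\leq2Q$, replacing $n$ by $n+h$ with $h\leq\ell$ changes the average of $Fg$ by $O(Q^2/N)=O(1/Q)$. We average over $h$, replace each block of $F$ by a nearby word, and bound the error using (\ref{eq: L1}). This gives
\begin{equation}\label{eq: words}
\Big|\E_{n\leq N}F(n)g(n)\Big|\leq\E_{n\leq N}\max_{w\in W}|g_w(n)|+O(\eta Q^\eps+Q^{-1}).
\end{equation}

Fix $w$, and write $g_w=Q^{-1}\sum_qg_{w,q}$, where
\[
g_{w,q}(n)=\theta_q\E_{h\leq\ell}w(h)c_q(n+h).
\]
The function $g_{w,q}$ is a linear combination of the characters $e(an/q)$ with $(a,q)=1$, and it is bounded by $4\tau(q)$. Expanding $|g_w|^{2k}$, we obtain $Q^{-2k}$ times a sum of at most $Q^{2k}$ products
\[
g_{w,q_1}\cdots g_{w,q_k}\,\overline{g_{w,q_{k+1}}\cdots g_{w,q_{2k}}}.
\]
Each product is $O(Q^\eps)$ and has period at most $(2Q)^{2k}$. Its average over $n\leq N$ therefore differs from its mean over a period by $O(Q^{2k+\eps}/N)=O(Q^{-k+\eps})$.

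If some prime divides exactly one $q_i$, then it divides the denominator of every frequency $\sum_i\pm a_i/q_i$ occurring in the product, and the mean vanishes. Otherwise $q_1\cdots q_{2k}$ is squarefull. There are $O(Q^k)$ squarefull numbers up to $(2Q)^{2k}$, and each has $O(Q^\eps)$ factorizations into $2k$ factors. It follows that, uniformly in $w$,
\[
\E_{n\leq N}|g_w(n)|^{2k}\ll Q^{-k+\eps}.
\]
By H\"older's inequality,
\[
\E_{n\leq N}\max_{w\in W}|g_w(n)|\ll\big(|W|\,Q^{-k+\eps}\big)^{1/(2k)}\ll Q^{-1/(4k)+\eps}.
\]
Together with (\ref{eq: words}), this proves the lemma.
\end{proof}

\subsection{The sieve}
For $R>1$ let
\[
S_R=\sum_{q\leq R}\frac{\mu^2(q)}{\varphi(q)},\qquad
\beta_R(n)=\frac1{S_R}\bigg(\sum_{q\leq R}\frac{\mu(q)}{\varphi(q)}c_q(n)\bigg)^2.
\]
The weight $\beta_R$ is nonnegative. If $p>R$ is prime, then $c_q(p)=\mu(q)$ for all $q\leq R$, and so
\begin{equation}\label{eq: majorant}
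\beta_R(p)=S_R\geq\log R.
\end{equation}

\begin{lem}\label{lem: sieve}
Let $F$ have exponent $\kappa$ and mean $\gamma$ on progressions. If $R=N^{1/(6\kappa+6)}$, then $\E_{n\leq N}\beta_R(n)F(n)\to\gamma$ as $N\to\infty$.
\end{lem}

\begin{proof}
Let $\omega(q)$ be the number of prime factors of $q$. We first show that
\begin{equation}\label{eq: expansion}
\beta_R=\sum_{q\leq R^2}\mu^2(q)b_R(q)c_q,\qquad b_R(1)=1,\qquad|b_R(q)|\leq\frac{3^{\omega(q)}}{\varphi(q)}.
\end{equation}
For squarefree $q$ put $\tilde c_q=c_q/\varphi(q)=\prod_{p\mid q}\tilde c_p$. Since $\tilde c_p$ takes only the values $1$ and $-1/(p-1)$, we have
\[
\tilde c_p^{\,2}=\frac1{p-1}+\frac{p-2}{p-1}\,\tilde c_p.
\]
Hence, for squarefree $q_1$ and $q_2$,
\[
\tilde c_{q_1}\tilde c_{q_2}=\sum_{dd'=(q_1,q_2)}\frac1{\varphi(d)}\bigg(\prod_{p\mid d'}\frac{p-2}{p-1}\bigg)\tilde c_{[q_1,q_2]/d}.
\]
Given $q$ and $d$, at most $3^{\omega(q)}$ pairs $q_1,q_2$ satisfy $d\mid(q_1,q_2)$ and $[q_1,q_2]=qd$. Summing $1/\varphi(d)$ over squarefree $d\leq R$ cancels the factor $1/S_R$ and gives the bound for $b_R(q)$. When $q=1$ the only pair is $q_1=q_2=d$, so $b_R(1)=1$.

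Now insert (\ref{eq: expansion}) into the average. The term $q=1$ tends to $\gamma$. Each fixed term $q>1$ tends to $0$, because $c_q$ is periodic with mean zero. Finally, $R^2=N^{1/(3\kappa+3)}$, so Lemma \ref{lem: ramanujan} applies to every dyadic range of $q$. It shows that the terms $q\geq Q_0$ contribute $O(Q_0^{-\delta/2})$ in total, uniformly in $N$. Let $N\to\infty$ and then $Q_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: criterion}]
Put $C=12\kappa+6$ and $R=N^{1/C}$. Let
\[
a_i=\overline{A_N(F_i)},\qquad\sigma=\sum_i|a_i|^2,\qquad F=\sum_ia_iF_i.
\]
The coefficients $a_i$ depend on $N$ but are bounded. We have $A_N(F)=\sigma$. By the Cauchy--Schwarz inequality and (\ref{eq: majorant}),
\[
\sigma^2\leq A_N(|F|^2)\leq\frac{N}{\pi(N)\log R}\sum_{i,j}a_i\overline{a_j}\E_{n\leq N}\beta_R(n)F_i(n)\overline{F_j(n)}+o(1),
\]
where the error term accounts for the primes up to $R$. The first factor on the right tends to $C$.

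Each product $F_i\overline{F_j}$ has exponent $2\kappa$, however large $r$ is, so Lemma \ref{lem: sieve} applies to it with our choice of $R$. For a diagonal term satisfying $|F_i|^2\leq\gamma_{ii}$, we apply the lemma to the constant sequence instead. The double sum is therefore at most $\|\gamma\|\sigma+o(1)$. Thus $\sigma^2\leq C\|\gamma\|\sigma+o(1)$, and the theorem follows.
\end{proof}

We will apply the criterion to uncountable families by means of the next lemma.

\begin{lem}\label{lem: selection}
Let $\mathcal F$ be a family of sequences, each bounded by $1$ and of exponent $\kappa$. Let $\eps>0$, and fix an integer $r>2(12\kappa+6)\eps^{-2}$. Call $F$ and $F'$ nearly orthogonal if $F\overline{F'}$ has a mean on progressions of modulus at most $1/r$. Then every sequence of integers tending to infinity has a subsequence $(N_j)$ for which there is a finite set $\mathcal E\subset\mathcal F$ such that
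\[
\limsup_{j\to\infty}|A_{N_j}(F)|\leq\eps
\]
for every $F\in\mathcal F$ that is nearly orthogonal to all members of $\mathcal E$.
\end{lem}

\begin{proof}
Start with $\mathcal E$ empty. As long as some $F$ violates the conclusion, add it to $\mathcal E$ and pass to a subsequence on which $|A_{N_j}(F)|>\eps$. Suppose that this happens $r$ times. The chosen sequences are pairwise nearly orthogonal, so Theorem \ref{thm: criterion} applies to them with $\gamma_{ii}=1$ and $\|\gamma\|\leq2$. It gives $r\eps^2\leq2(12\kappa+6)$, a contradiction.
\end{proof}

\subsection{Unipotent orbits}\label{sec: orbits}
Let $d=\dim G$, and fix a norm on the Lie algebra $\mathfrak g$. We call a bounded function $f$ on $X$ \emph{Lipschitz} if $|f(y\exp v)-f(y)|\ll\|v\|$ for all $y\in X$ and $v\in\mathfrak g$. Every $f\in C^1_c(X)$ is Lipschitz.

\begin{lem}\label{lem: complexity}
For $f\in C^1_c(X)$, $x\in X$ and $s>0$, the sequence $f(xu^{sn})$ has exponent $d^2-d+1$.
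\end{lem}

\begin{proof}
After reparametrizing $U$ we may take $s=1$. For $0<\rho\leq1$, cover the support of $f$ by $O(\rho^{-d})$ sets $\{y_i\exp v:\|v\|\leq\rho\}$. If the block $(f(xu^{n+h}))_{h\leq\ell}$ is not identically zero, then $xu^{n+h_0}=y_i\exp v$ for some $h_0\leq\ell$, some $i$ and some $\|v\|\leq\rho$. For every $h\leq\ell$ we then have
\[
xu^{n+h}=y_iu^{h-h_0}\exp\big(\Ad(u^{h_0-h})v\big).
\]
Unipotence gives $\|\Ad(u^{h_0-h})\|\ll\ell^{d-1}$. If $\rho$ is a small constant multiple of $\eta\ell^{1-d}$, the block is thus within $\eta$ of the word $(f(y_iu^{h-h_0}))_{h\leq\ell}$. Counting the choices of $h_0$ and $i$, and including the zero word, we need $O(\ell^{1+d(d-1)}\eta^{-d})$ words.
\end{proof}

We turn to correlations. Let $X=\X$ and $X'=\Gamma'\backslash G$, let $x\in X$ and $x'\in X'$ have dense $U$-orbits, and let $s,s'>0$. For each integer $q\geq1$, apply Theorem \ref{thm: ratner} to the orbit
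\begin{equation}\label{eq: triple}
t\mapsto(xu^{st},\,x'u^{s't},\,t)\in X\times X'\times\R/q\Z.
\end{equation}
We obtain a connected subgroup $H_q\subset G\times G\times\R$ and a limit measure $\lambda_q$. Dense $U$-orbits are equidistributed, so the first two marginals of $\lambda_q$ are the invariant measures. An orbit of a Lie subgroup of smaller dimension is a null set. Hence $H_q$ projects onto each copy of $G$.

\begin{lem}\label{lem: discrete}
Let $f$ and $f'$ be Lipschitz functions on $X$ and $X'$, and let $\gamma\in\mathbb{C}$. Suppose that
\[
\int\big(f(y)\overline{f'(y')}-\gamma\big)\psi(t)\,\mathrm{d}\lambda_q(y,y',t)=0
\]
for all $q\geq1$ and all $\psi\in C(\R/q\Z)$. Then $f(xu^{sn})\overline{f'(x'u^{s'n})}$ has mean $\gamma$ on progressions.
\end{lem}

\begin{proof}
The function $\Phi(t)=f(xu^{st})\overline{f'(x'u^{s't})}-\gamma$ is bounded and Lipschitz on $\R$. Given $q$ and $a$, take $\psi\geq0$ supported within $\eps$ of $a$, with $\int_0^q\psi=1$. Then
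\[
\E_{n\leq N}\Phi(qn+a)=\frac1N\int_0^{qN}\Phi(t)\psi(t)\,\mathrm{d}t+O(\eps)+o(1).
\]
The first term on the right tends to zero by hypothesis, and $\eps$ is arbitrary.
\end{proof}

\begin{prop}\label{prop: semisimple}
Suppose that $G$ is semisimple, and let $\lambda$ be the limit distribution of $(xu^{st},x'u^{s't})$ in $X\times X'$. For Lipschitz $f$ and $f'$, the sequence $f(xu^{sn})\overline{f'(x'u^{s'n})}$ has mean $\int f\otimes\overline{f'}\,\mathrm{d}\lambda$ on progressions.
\end{prop}

\begin{proof}
Let $\mathfrak h_q$ be the Lie algebra of $H_q$, and $\mathfrak h$ its projection to $\mathfrak g\oplus\mathfrak g$. The radical of $\mathfrak h$ projects to a solvable ideal in each copy of $\mathfrak g$, so it is zero. Thus $\mathfrak h$ is semisimple, and $[\mathfrak h_q,\mathfrak h_q]=\mathfrak h\oplus0$. Since $\mathfrak h_q$ contains a vector with last coordinate $1$, it follows that $\mathfrak h_q=\mathfrak h\oplus\R$. So $\lambda_q$ is invariant under translations of the last coordinate, and is the product of $\lambda$ with the uniform measure. Now apply Lemma \ref{lem: discrete}.
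\end{proof}

\section{The case $G=SL_2(\R)$}\label{sec: sl2}

\subsection{$\Gamma$ is an arbitrary lattice}
Here we need only the following well-known case of Ratner's description of joinings.

\begin{lem}\label{lem: inequivalent}
If $x\in X$ and $x'\in X'$ are non-periodic and inequivalent, then $(xu^t,x'u^t)$ is equidistributed in $X\times X'$.
\end{lem}

\begin{proof}
The subgroup $H\subset G\times G$ given by Theorem \ref{thm: ratner} projects onto both factors. Suppose that $H\neq G\times G$. Since $\mathfrak g$ is simple, the Lie algebra of $H$ is the graph of an automorphism of $\mathfrak g$, and this automorphism fixes the generator of $U$. Every automorphism of $\mathfrak{sl}_2(\R)$ is conjugation by an element of $GL_2(\R)$, and an element commuting with $U$ is a scalar multiple of some $u^c$. Hence $H=\{(h,u^chu^{-c}):h\in G\}$. The stabilizer of $(x,x')$ is a lattice in $H$, and its first projection is $\Gamma_x\cap\Gamma_{x'u^c}$. So $x$ and $x'$ are equivalent.
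\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sl2}]
It suffices to prove the inequality for a finite family with all $v_i<1$. Let $O_i$ be the complement of the closure of the prime orbit of $x_i$. Choose a nonzero $f_i\in C^1_c(O_i)$ with $0\leq f_i\leq1$, let $a_i\in(0,1)$ be its integral, and put
\[
F_i(n)=\frac{f_i(x_iu^n)-a_i}{\sqrt{a_i(1-a_i)}}.
\]
By Lemma \ref{lem: complexity}, these sequences have exponent $7$. By Proposition \ref{prop: semisimple} and Lemma \ref{lem: inequivalent}, the product $F_i\overline{F_j}$ has mean zero on progressions when $i\neq j$. The variance of $f_i$ is at most $a_i(1-a_i)$, so the same proposition shows that $|F_i|^2$ has a mean on progressions which is at most $1$.

On the other hand, $f_i(x_iu^p)=0$ for all primes $p$, and so $|A_N(F_i)|^2=a_i/(1-a_i)$ for every $N\geq2$. Theorem \ref{thm: criterion} yields
\[
\sum_i\frac{a_i}{1-a_i}\leq12\cdot7+6=90.
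\]
Letting $a_i$ increase to $1-v_i$ gives the inequality. In particular, every $v_i$ is positive.

A prime orbit which is not dense has $v_i<1$. Hence only countably many equivalence classes contain a non-periodic point with such an orbit.

Next, a lattice $\Delta\subset G$ is commensurable with only countably many lattices. Indeed, these are finitely generated subgroups of the commensurator of $\Delta$. The commensurator is countable, since each of its elements is determined up to sign by the homomorphism it induces from a finite-index subgroup of $\Delta$ into $\Delta$.

There is therefore a countable list of lattices such that every exceptional horocycle, on any quotient, contains a point whose stabilizer is on the list. The stabilizers of points of $\X$ are conjugates of $\Gamma$, and only countably many points of $\X$ share a given stabilizer. The remaining assertions follow.
\end{proof}

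\subsection{$\Gamma=SL_2(\Z)$}
Near a deep excursion into the cusp, a horocycle follows closed horocycles of bounded length. This approximation appears in \cite{SU} and underlies the density theorems of \cite{KR}. Under the hypothesis of Theorem \ref{thm: explicit}, it lasts long enough for the following result to apply. Here $\|\cdot\|$ is the distance to the nearest integer.

\begin{thm}[\cite{MSTT} Corollary 1.3 (ii)]\label{thm: MSTT}
Let $\eps>0$, $Z\geq3$ and $Z^{5/8+\eps}\leq\ell\leq Z^{1-\eps}$. Let $P(n)=\sum_{i=0}^k\alpha_i(n-Z)^i$ be a real polynomial. Then
\[
\bigg|\sum_{Z<n\leq Z+\ell}\Lambda(n)e(P(n))\bigg|\leq\frac{\ell}{\log Z},
\]
unless there is an integer $1\leq h\leq(\log Z)^C$ with $\ell^i\|h\alpha_i\|\leq(\log Z)^C$ for all $1\leq i\leq k$. The constant $C$ depends only on $k$ and $\eps$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm: explicit}]
Since $\Gamma\cdot\infty$ is dense in $\mathbb{P}^1(\R)$ and $-I\in\Gamma$, the points
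\[
\Gamma u^{y_0}\begin{pmatrix}1/D_0&0\\0&D_0\end{pmatrix},\qquad y_0\in\R,\quad D_0>0,
\]
are dense in $X$. It suffices to approximate one such point.

Write $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, so that $\alpha=a/c$. We may assume that $c>0$. Let $r/q$ be one of the given fractions, and let $q\to\infty$. Choose $\gamma\in\Gamma$ with bottom row $(q,-r)$. The bottom row of $\gamma g$ is $(c(q\alpha-r),\,-q/c+o(1))$, and we write it as $(1/B,\,-t_0/B)$. Then $B$ and $t_0$ are positive, $B\gg q^{w-1}$, and $t_0\asymp qB$. In particular,
\begin{equation}\label{eq: B}
t_0^{1-1/w}\ll B=o(t_0),\qquad\text{where }1-1/w>5/8.
\end{equation}
Let $a'$ be the upper left entry of $\gamma g$. For $t>t_0$, comparing entries gives
\[
\gamma gu^t=u^{\phi(t)}\begin{pmatrix}1/D(t)&0\\1/B&D(t)\end{pmatrix},
\]
where
\[
D(t)=\frac{t-t_0}B,\qquad\phi(t)=a'B-\frac{B^2}{t-t_0}.
\]

Put $Z=\lceil t_0+D_0B\rceil$ and $\ell=B^{1-\eps}$. By (\ref{eq: B}), we can fix $\eps\in(0,1/4)$ so that $Z^{5/8+\eps}\leq\ell\leq Z^{1-\eps}$ for large $q$. On the interval $I=(Z,Z+\ell]$ we have $D(t)=D_0+o(1)$. It remains to find a prime $p\in I$ with $\phi(p)$ close to $y_0$ modulo $1$.

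Fix $k\geq2/\eps$, and let $P$ be the Taylor polynomial of $\phi$ of degree $k$ at $Z$. On $I$ we have $\phi-P\ll B(\ell/B)^{k+1}=o(1)$. The quadratic coefficient of $P$ is $\alpha_2=-B^2/(Z-t_0)^3$, so $|\alpha_2|\asymp1/B$. For a fixed integer $j\neq0$ and $1\leq h\leq(\log Z)^C$, it follows that
\[
\ell^2\|hj\alpha_2\|\gg B^{1-2\eps}.
\]
This exceeds every power of $\log Z$, so the bound of Theorem \ref{thm: MSTT} holds for $jP$. Huxley's theorem \cite{Hu} gives $\sum_{n\in I}\Lambda(n)\sim\ell$, since $5/8>7/12$. Higher prime powers contribute $o(\ell)$. Therefore
\[
\sum_{p\in I}\log p\sim\ell,\qquad\sum_{p\in I}e(j\phi(p))\log p=o(\ell)\quad(j\neq0).
\]
By Weyl's criterion the numbers $\phi(p)$, for $p\in I$, become equidistributed modulo $1$. This completes the proof.
\end{proof}

\section{The general semisimple case}\label{sec: semisimple}

Fix once and for all a countable set $\mathcal D\subset C^1_c(X)$ of functions bounded by $1/2$, whose linear span is uniformly dense in $C_c(X)$. In this section we write $f_0=f-\int f\,\mathrm{d}m$ for $f\in\mathcal D$. The sequences $f_0(xu^{sn})$ are bounded by $1$, and by Lemma \ref{lem: complexity} they all have the same exponent.

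\subsection{Large steps}
Two orbits run at very different speeds are almost uncorrelated, wherever they start.

\begin{prop}\label{prop: speeds}
Let $G$ be semisimple, $f\in\mathcal D$ and $\delta>0$. There is a $\rho>0$ such that, whenever $x,x'\in X^\circ$ and $s'\geq\rho s>0$, the mean of $f_0(xu^{sn})\overline{f_0(x'u^{s'n})}$ on progressions has modulus at most $\delta$.
\end{prop}

\begin{proof}
We may assume that $X^\circ$ is nonempty, so that $U$ acts ergodically on $(X,m)$ by Theorem \ref{thm: ratner}. By the mean ergodic theorem, we can fix $T$ so that
\[
f_T(y)=\frac1T\int_0^Tf_0(yu^t)\,\mathrm{d}t
\]
has $L^2(m)$ norm at most $\delta/2$.

The measure $\lambda$ of Proposition \ref{prop: semisimple} is invariant under $(u^{ts/s'},u^t)$ for all $t$. Averaging over $0\leq t\leq T$ and using that $f_0$ is Lipschitz, we find
\begin{align*}
\int f_0\otimes\overline{f_0}\,\mathrm{d}\lambda
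&=\frac1T\int_0^T\!\!\int f_0(yu^{ts/s'})\overline{f_0(y'u^t)}\,\mathrm{d}\lambda(y,y')\,\mathrm{d}t\\
&=\int f_0\otimes\overline{f_T}\,\mathrm{d}\lambda+O_f(T/\rho).
\end{align*}
The second marginal of $\lambda$ is $m$, so the last integral has modulus at most $\delta/2$. Now take $\rho$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: step}]
Fix $f\in\mathcal D$ and $\eps>0$. Apply Lemma \ref{lem: selection} to the family
\[
F_{x,s}(n)=f_0(xu^{sn}),\qquad x\in X^\circ,\quad s>0.
\]
We obtain a subsequence $(N_j)$ and finitely many pairs $(x_i,s_i)$. Let $\rho$ be given by Proposition \ref{prop: speeds} with $\delta=1/r$. If $s\geq\rho s_i$ for all $i$, then $F_{x,s}$ is nearly orthogonal to every $F_{x_i,s_i}$, for any $x\in X^\circ$. Hence, for all large $s$,
\[
\sup_{x\in X^\circ}\limsup_{j\to\infty}|A_{N_j}(F_{x,s})|\leq\eps.
\]
This property passes to further subsequences. By a diagonal argument, one subsequence works for all $f\in\mathcal D$ and all rational $\eps>0$. Linearity and uniform approximation give the stated limit for every $f\in C_c(X)$.

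For the first assertion, fix one such subsequence and take a nonzero $f\geq0$ with compact support in $O$.
\end{proof}

\subsection{Irreducible lattices}
We now keep the step equal to $1$, and describe the orbits that can correlate with a given one. For a closed normal subgroup $K\subset G$, let $L^2(X)^K$ be the space of $K$-invariant vectors, and let
\[
L_K=\{h\in G:hu^th^{-1}u^{-t}\in K\text{ for all }t\in\R\}.
\]
This is the preimage of the centralizer of $U$ in $G/K$, and so is a closed subgroup. The next proposition holds for every connected Lie group $G$.

\begin{prop}\label{prop: linked}
Let $x\in X$ have dense $U$-orbit. There is a countable set $\mathcal C(x)$ of pairs $(y,K)$, with $y\in X$ and $K\subset G$ closed and normal, that has the following property. Let $x'\in X$ have dense $U$-orbit, and let $\phi$ be a Lipschitz function on $X$. Suppose that $\phi\perp L^2(X)^K$ for every $(y,K)\in\mathcal C(x)$ with $x'\in yL_K$. Then $\phi(xu^n)\overline{\phi(x'u^n)}$ has mean zero on progressions.
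\end{prop}

\begin{proof}
Fix $g$ with $x=\Gamma g$. For $q\geq1$ and a point $x'=\Gamma g'$ with dense orbit, consider the group $H_q$ attached to (\ref{eq: triple}) with $s=s'=1$. Put
\[
K=\{h\in G:(e,h,0)\in H_q\},\qquad\widetilde H=(g,g',0)H_q(g,g',0)^{-1}.
\]
The closed subgroup $K$ is normal, because $H_q$ projects onto the second copy of $G$. It follows that $K=\{h:(e,h,0)\in\widetilde H\}$, so $\widetilde H$ determines $K$. By Theorem \ref{thm: ratner}, only countably many pairs $(q,\widetilde H)$ arise.

Suppose that $g'$ and $g''$ give rise to the same pair. Then $\widetilde H$ contains both
\[
(gu^tg^{-1},\,g'u^tg'^{-1},\,t)\quad\text{and}\quad(gu^tg^{-1},\,g''u^tg''^{-1},\,t)
\]
for all $t$. The middle coordinates therefore agree modulo $K$, which says that $g''^{-1}g'\in L_K$. For each pair $(q,\widetilde H)$ that arises, choose one $g''$ giving rise to it, and put $(\Gamma g'',K)$ into $\mathcal C(x)$.

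Now let $x'$ and $\phi$ be as in the statement, and let $q\geq1$. By construction, there is a pair $(y,K)\in\mathcal C(x)$ such that $x'\in yL_K$ and $\lambda_q$ is invariant under $\{e\}\times K\times\{0\}$. For $\psi\in C(\R/q\Z)$, consider the functional
\[
\xi\mapsto\int\phi(z)\overline{\xi(z')}\psi(t)\,\mathrm{d}\lambda_q(z,z',t).
\]
It is bounded on $L^2(X)$, since the second marginal of $\lambda_q$ is $m$, and it is $K$-invariant. It is therefore represented by a vector in $L^2(X)^K$, and so vanishes at $\xi=\phi$. Lemma \ref{lem: discrete} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main} for irreducible lattices]
Let $G$ be semisimple without compact factors, and let $\Gamma$ be irreducible. If a closed normal subgroup $K$ has positive dimension, then $\Gamma K$ is dense in $G$, so $L^2(X)^K$ consists of the constants. If $K$ is discrete, then $L_K$ is the centralizer $C_G(U)$, because $U$ is connected.

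For generic $x$, let $E_x$ be the union of the orbits $yL_K$ over the pairs $(y,K)\in\mathcal C(x)$ with $K$ discrete. This is a countable union of $C_G(U)$-orbits. By Proposition \ref{prop: linked}, for all $f\in\mathcal D$ and all generic $x'\notin E_x$,
\begin{equation}\label{eq: orthogonal}
f_0(xu^n)\overline{f_0(x'u^n)}\ \text{ has mean zero on progressions.}
\end{equation}

Fix $f\in\mathcal D$ and a rational $\eps>0$. Apply Lemma \ref{lem: selection} to the sequences $F_x(n)=f_0(xu^n)$ with $x$ generic. In view of (\ref{eq: orthogonal}), we obtain a subsequence and finitely many generic points $x_i$ such that $\limsup_j|A_{N_j}(F_x)|\leq\eps$ for every generic $x\notin\bigcup_iE_{x_i}$.

Do this successively for the countably many pairs $(f,\eps)$, and pass to a diagonal subsequence. Let $E$ be the union of all the sets $E_{x_i}$ that occur. Then
\begin{equation}\label{eq: conclusion}
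\frac1{\pi(N_j)}\sum_{p\leq N_j}f_0(xu^p)\to0
\end{equation}
for every generic $x\notin E$ and every $f\in\mathcal D$. This gives the convergence in the theorem for all $f\in C_c(X)$. Since the limit $m$ is a probability measure, no mass escapes, and the convergence extends to bounded continuous functions.
\end{proof}

\begin{rem}\label{rem: sharp}
The proofs in this section apply to any set of primes of positive lower relative density, with a larger constant in Theorem \ref{thm: criterion}. In that generality, exceptional orbits do exist. Indeed, let $x\in X^\circ$. By (\ref{eq: majorant}), Lemma \ref{lem: sieve} and Proposition \ref{prop: semisimple}, the primes $p$ for which $xu^p$ lies in a sufficiently small ball have upper relative density less than $1/2$. Along the remaining primes, the orbit of $x$ is not dense.
\end{rem}

\section{The general case}\label{sec: general}

Let $G$ be any connected Lie group. We may assume that a generic point exists. On a torus, any two orbits correlate, so the Bessel inequality is of no use. We show that a torus factor is the only obstruction of this kind.

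Let $M$ be the smallest closed normal subgroup of $G$ containing all the commutators $hu^th^{-1}u^{-t}$, with $h\in G$ and $t\in\R$. For a closed normal subgroup $K$, we then have
\begin{equation}\label{eq: dichotomy}
L_K=G\quad\text{if and only if}\quad K\supset M.
\end{equation}
Put $\Delta=\overline{\Gamma M}$ and $Y=\Delta\backslash G$.

\begin{lem}\label{lem: torus}
The subgroup $\Delta$ is normal, $Y$ is a torus, and $u$ acts on $Y$ as a minimal rotation.
\end{lem}

\begin{proof}
The group $M$ acts trivially on $Y$, so the action of $U$ on $Y$ commutes with that of $G$. Some orbit of $u$ in $Y$ is dense and $G$ acts transitively, so every orbit of $u$ is dense. Now $\Delta$ fixes the base point of $Y$. It therefore fixes each point of its $u$-orbit, and hence each point of $Y$. Thus $\Delta$ is normal. The connected Lie group $Y$ has a dense cyclic subgroup and finite Haar measure, so it is abelian and compact.
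\end{proof}

Let $\Pi$ be the orthogonal projection of $L^2(X)$ onto $L^2(X)^M$.

\begin{lem}\label{lem: projection}
If $f\in C^1_c(X)$, then $\Pi f$ is the pullback of a Lipschitz function on $Y$, and $\|\Pi f\|_\infty\leq\|f\|_\infty$.
\end{lem}

\begin{proof}
The projection $\Pi$ is a conditional expectation, so it does not increase the $L^\infty$ norm. It commutes with $G$ because $M$ is normal. Hence
\[
\|(\Pi f)(\,\cdot\,\exp v)-\Pi f\|_\infty\leq\|f(\,\cdot\,\exp v)-f\|_\infty\ll\|v\|.
\]
The convolutions of $\Pi f$ with an approximate identity therefore converge uniformly, and their limit is a Lipschitz representative of $\Pi f$. This representative is continuous and $M$-invariant, so it descends to $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main} for general $G$]
Choose $\mathcal D$ as in Section \ref{sec: semisimple}, and now put $f_0=f-\Pi f$ for $f\in\mathcal D$. By Lemma \ref{lem: projection}, $f_0$ is Lipschitz and bounded by $1$.

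A block of the sequence $\Pi f(xu^n)$, of any length, is determined to within $O(\eta)$ once its initial point on $Y$ is known to within $\eta$. So this sequence has exponent $0$. By Lemma \ref{lem: complexity}, the sequence $f_0(xu^n)$ has exponent $d^2-d+1$.

For generic $x$, let $E_x$ be the union of the orbits $yL_K$ over those pairs $(y,K)\in\mathcal C(x)$ for which $L_K\neq G$. For every other pair we have $K\supset M$ by (\ref{eq: dichotomy}), and hence $f_0\perp L^2(X)^K$. Proposition \ref{prop: linked} shows that (\ref{eq: orthogonal}) holds for all generic $x'\notin E_x$.

The passage from (\ref{eq: orthogonal}) to (\ref{eq: conclusion}) used only Lemma \ref{lem: selection} and a diagonal argument. We thus obtain a subsequence $(N_j)$ and a countable union $E$ of orbits of proper closed subgroups, such that (\ref{eq: conclusion}) holds for all generic $x\notin E$ and all $f\in\mathcal D$.

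It remains to treat $\Pi f$. By Lemma \ref{lem: torus}, every nontrivial character of $Y$ takes the value $e(\theta)$ at $u$ for some irrational $\theta$. Vinogradov's theorem (see \cite[Chapter 13]{IK}) gives $\sum_{p\leq N}e(p\theta)=o(\pi(N))$. Hence every prime orbit in $Y$ is equidistributed, and
\[
\frac1{\pi(N)}\sum_{p\leq N}\Pi f(xu^p)\to\int_X\Pi f\,\mathrm{d}m=\int_Xf\,\mathrm{d}m.
\]
Adding this to (\ref{eq: conclusion}) proves the theorem for $f\in\mathcal D$. As before, it follows for all bounded continuous $f$.
\end{proof}

\end{document}
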